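\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Qpbar}{\overline{\mathbb{Q}}_p}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Kb}{\breve{K}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sigmabar}{\overline{\sigma}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\JL}{JL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ind}{Ind}
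\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Mod $p$ Jacquet--Langlands for reductive groups]{A mod $p$ Jacquet--Langlands correspondence for reductive groups and the Breuil--M\'ezard conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every connected reductive group over a $p$-adic field, we construct a mod $p$ Jacquet--Langlands map on Serre weights, and prove that it is the reduction modulo $p$ of the transfer of types to the quasi-split inner form. There is no restriction on $p$, on ramification or on depth. It follows that the Breuil--M\'ezard conjecture for a quasi-split group implies the conjecture for all of its inner forms. We also prove an endoscopic version, evaluate the map on all of Yu's supercuspidal types, and show unconditionally that it governs the weights of mod $p$ algebraic modular forms.
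\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Breuil--M\'ezard conjecture \cite{BM,EG} describes the special fibres of potentially semistable deformation rings in terms of the reductions modulo $p$ of types. It is closely tied to automorphy lifting \cite{Kisin}, and it underlies the general form of the weight part of Serre's conjecture \cite{GHS}. It is now studied for general reductive groups: Feng and Le Hung \cite{FLH} prove it for unramified groups and generic tame types, and Pham and Yin \cite{PY} treat split groups in small crystalline weights. For wild types in dimension three, see \cite{BLL}.

The deformation rings depend only on the $L$-group, so they are shared by all inner forms of a given group. The types and the Serre weights are not. One therefore expects a Jacquet--Langlands correspondence for Serre weights, compatible with the correspondence for types in characteristic zero. Gee and Geraghty \cite{GG} found such a correspondence for quaternion algebras, and recorded Herzig's observation that it is Deligne--Lusztig induction. Dotto \cite{Dotto} extended their theorem to central division algebras. He also reported a conjecture of Yao that the same holds for $\GL_m(D)$, and proposed Lusztig induction as the correspondence in that case. Both papers rest on an explicit description of the types and their characters.

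In this paper we construct the correspondence, and prove its compatibility with reduction modulo $p$, for all connected reductive groups and all primes. The proof uses neither a classification of types nor the local Langlands correspondence. We now describe the results.

Let $G$ be a connected reductive group over a finite extension $K$ of $\Q_p$ with residue field $k$, and let $G^*$ be its quasi-split inner form. We fix a special parahoric subgroup $P_0$ of $G^*(K)$, hyperspecial if $G^*$ is unramified, and write $\sG$ for its reductive quotient. Let $J$ be an open subgroup of a parahoric subgroup of $G(K)$, and let $\sigma$ be a smooth finite-dimensional $\Qpbar$-representation of $J$. A \emph{transfer} of $\sigma$ is a linear combination $\sigma^*$ of representations of $P_0$ whose character has the same stable orbital integrals as that of $\sigma$, up to the Kottwitz sign. Spectrally, this says that $\sigma$ and $\sigma^*$ have the same multiplicities in corresponding stable characters. Write $R(-)$ for the Grothendieck group of mod $p$ representations. We define an explicit homomorphism
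\[
\JL\colon R(J)\longrightarrow R(\sG(k)),
\]
and our main theorem (Theorem~\ref{thm:main}) states that \emph{every $\sigma$ has a transfer $\sigma^*$, and that}
\begin{equation}\label{eq:intro}
\JL(\overline{\sigma\otimes W})=\overline{\sigma^*\otimes W}
\end{equation}
\emph{for every transfer $\sigma^*$ and every algebraic representation $W$.} For $\GL_m(D)$ the map $\JL$ is Lusztig induction up to sign, as Dotto proposed. The theorem has content even for $G=G^*$, since supercuspidal types often live on parahoric subgroups other than $P_0$.

The idea of the proof is that a Brauer character is a singular orbital integral. The value of the Brauer character of $\overline{\sigma^*}$ at an element $s$ of order prime to $p$ is, up to a volume, the stable orbital integral at $s$ of the character of $\sigma^*$. By a theorem of Kottwitz, matching at regular elements propagates to singular ones. This dictates the definition of $\JL$. Two further points need proof: that $\JL$ has integer coefficients, and that transfers can be found on the single group $P_0$.

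We deduce that the Breuil--M\'ezard conjecture for $P_0$ implies the conjecture for every inner form and every $J$ (Theorem~\ref{thm:BM}). We do not prove the conjecture for $P_0$ itself. The following results, like (\ref{eq:intro}), are unconditional.
\begin{itemize}
\item Endoscopic transfer commutes with reduction modulo $p$, provided that the algebraic weight is transferred at the same time (Theorem~\ref{thm:endo}).
\item There is a closed formula for $\JL(\sigmabar)$ when $\sigma$ is any of Yu's types (Theorem~\ref{thm:Yu}). An unramified toral type of depth $r$ gives a Deligne--Lusztig representation tensored with $\St^{\otimes r}$. For $\GL_2$, such formulas are in the appendix to \cite{BD}.
\item The cycle identities of Feng and Le Hung hold for all inner forms (Corollary~\ref{cor:FLH}).
\item The multiplicities of the Serre weights of a mod $p$ Hecke eigensystem, on two definite inner forms which differ at $p$, are related by $\JL$ (Theorem~\ref{thm:global}). This includes exceptional groups. Compare the mod $\ell$ Jacquet--Langlands transfer for Shimura varieties in \cite{vHS}.
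\end{itemize}

Besides Kottwitz's work \cite{KoTam}, we borrow two ideas. Descent along the topological Jordan decomposition is used as in Kazhdan and Varshavsky's study of Deligne--Lusztig functions \cite{KV}. The index calculation in Theorem~\ref{thm:Yu} follows Schwein's calculation of formal degrees \cite{Schwein}.

\subsection{Notation}
Fix an isomorphism $\Qpbar\cong\mathbb{C}$. Let $q=|k|$, and let $\Kb$ be the completed maximal unramified extension of $K$. Fix an inner twist $\psi\colon G\to G^*$, which we may take to be defined over an unramified extension. We write $G_\delta$ for the centraliser of $\delta$. If $\delta\in G(K)$ and $\gamma\in G^*(K)$ are semisimple with connected centralisers, we write $\delta\approx\gamma$ when $\psi(\delta)$ and $\gamma$ are conjugate over $\overline K$. The Kottwitz sign is $e(G)=(-1)^{\operatorname{rk}_KG^*-\operatorname{rk}_KG}$. For a connected reductive group $\sH$ over $k$, put $\epsilon_\sH=(-1)^{\operatorname{rk}_k\sH}$, and let $\St_\sH$ be the Steinberg representation of $\sH(k)$. We factor a positive integer as $n=n_pn_{p'}$.

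Our reference for Bruhat--Tits theory is \cite{KP}. Let $G(K)_0$ be the kernel of the Kottwitz homomorphism. The parahoric subgroups are the stabilisers in $G(K)_0$ of points of the building, so every compact subgroup of $G(K)_0$ lies in one. A parahoric subgroup $P$ has a pro-$p$ radical $P_+$ and a reductive quotient $\sP$, with $P/P_+=\sP(k)$ and $\operatorname{rk}_k\sP=\operatorname{rk}_KG$. Throughout, $J$ denotes a compact open subgroup of $G(K)_0$, and $J/{\sim}$ its set of conjugacy classes.

An element is \emph{$p$-regular} if it has finite order prime to $p$, and \emph{topologically unipotent} if its $p^n$-th powers tend to $1$. A compact element $\gamma$ is uniquely a commuting product $tu$ of such elements, and both lie in the closure of $\langle\gamma\rangle$. We use the following standard facts without comment. If $U$ is a closed normal pro-$p$ subgroup of $J$, then $p$-regular elements of $J/U$ lift to $p$-regular elements $t$ of $J$, uniquely up to $U$-conjugacy, and $Z_J(t)\to Z_{J/U}(t)$ is onto. The same holds over $\Kb$ for a parahoric subgroup and its pro-unipotent radical.

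The group $R(J)$ is the Grothendieck group of finite-dimensional smooth $\Fpbar$-representations of $J$, so that $R(P)=R(\sP(k))$. The Brauer character $\sigmabar\mapsto\chi_{\sigmabar}$ identifies $R(J)\otimes\Qpbar$ with the class functions on the $p$-regular elements of $J$. A \emph{virtual type} on $J$ is a $\Qpbar$-linear combination $\sigma$ of irreducible smooth $\Qpbar$-representations of $J$. Equivalently, it is a locally constant class function $\chi_\sigma$.

An \emph{algebraic representation} $W$ is one of $(\Res_{K/\Q_p}G)_{\Qpbar}$. We regard it as a representation of both $G(K)$ and $G^*(K)$; then $\chi_W(\delta)=\chi_W(\gamma)$ if $\delta\approx\gamma$. The reduction $\overline{\sigma\otimes W}$ has as Brauer character the restriction of $\chi_\sigma\chi_W$ to the $p$-regular elements.

\section{A mod $p$ Jacquet--Langlands map for parahoric subgroups}\label{sec:JL}

We assume that the derived group of $G$ is simply connected, and remove this assumption at the end of the section. Centralisers of semisimple elements are then connected.

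Let $T^*$ be a maximal $K$-torus in a Borel $K$-subgroup of $G^*$, and let $S$ be its maximal $\Kb$-split subtorus. Let $\Phi$ and $W_0$ be the root system and Weyl group of $(G^*_{\Kb},S)$. As in \cite[\S4]{Gross}, choose a Frobenius-fixed special vertex in the apartment of $S$ at which the roots of the reductive quotient $\sG$ are the $a\in\Phi$ with $2a\notin\Phi$. Let $P_0\subset G^*(K)$ be its parahoric subgroup. The reduction $\sS$ of $S$ is a maximal torus of $\sG$, with Weyl group $W_0$.

The simple coroots of $\sG$ are the sums of the inertia orbits of absolute simple coroots of $G^*$. These form a basis of $X_*(S)\cap X_*(T^*\cap G^*_{\mathrm{der}})$. Hence the derived group of $\sG$ is also simply connected.

\begin{lem}\label{lem:cent}
Let $P\subset G(K)$ be the parahoric subgroup attached to a point $x$, and let $t\in P$ be $p$-regular.
\begin{enumerate}
\item The element $t$ lies in a maximal split torus $S'$ of $G_{\Kb}$ whose apartment contains $x$.
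\item There is a parahoric subgroup of $G_t(K)$ with pro-$p$ radical $Z_{P_+}(t)$ and reductive quotient $\sP_t^\circ$. It is normal in $Z_P(t)$, of index prime to $p$.
\end{enumerate}
\end{lem}

\begin{proof}
The image of $t$ in $\sP(\bar k)$ is semisimple, so it lies in the reduction of some maximal split torus whose apartment contains $x$. Its Teichm\"uller lift to that torus is conjugate to $t$ under the pro-unipotent radical. This proves (1).

Let $\mathcal P$ be the parahoric group scheme. The centraliser $\mathcal P_t$ is smooth, as the order of $t$ is invertible. The group $G_t$ contains $Z_G(S')$, its root groups are the $t$-fixed points $U_a^t$ of the root groups of $G$, and $x$ restricts to a valuation of this root datum. Taking $t$-fixed points in the big cell of $\mathcal P$ gives the big cell attached to this valuation. So the identity component of $\mathcal P_t$ is a parahoric group scheme of $G_t$.

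The special fibre of $\mathcal P_t$ is an extension of $\sP_t$ by the $t$-fixed points of the unipotent radical, and the latter group is connected. Finally $\sP_t/\sP_t^\circ$ has order prime to $p$. This proves (2).
\end{proof}

\begin{lem}\label{lem:classes}
If $t\in G(K)_0$ is $p$-regular, then $t\approx s$ for some $p$-regular $s\in P_0$, which is unique up to $P_0$-conjugacy. For every $p$-regular $s\in P_0$, the group $G^*_s$ is quasi-split, and $Z_{P_0}(s)$ is a parahoric subgroup of $G_s^*(K)$ with reductive quotient $\sG_s$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:cent}(1), $\psi(t)$ is $G^*(\Kb)$-conjugate to the Teichm\"uller lift $s'$ of a point of $\sS(\bar k)$. Suppose two such lifts are geometrically conjugate. They are then $G^*(\Kb)$-conjugate, because $H^1(\Kb,G^*_{s'})$ is trivial by Steinberg's theorem. As the maximal split tori of $G^*_{s'}$ are conjugate, they are even $W_0$-conjugate.

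The geometric class of $\psi(t)$ is Galois stable, so $t$ determines a Frobenius-stable $W_0$-orbit in $\sS(\bar k)$. Since $\sG_{\mathrm{der}}$ is simply connected, such orbits correspond bijectively to semisimple classes in $\sG(k)$, and hence to $p$-regular classes in $P_0$. Applied to an element of $P_0$, this procedure returns its own class. The first assertion follows.

The group $\sG_s$ is connected, so the assertion about $Z_{P_0}(s)$ follows from Lemma~\ref{lem:cent}(2). Choose a Borel subgroup and a maximal torus in it for $\sG_s$, both defined over $k$. Lift the torus to an unramified $K$-torus $S'$ of $G^*_s$. It is maximal $\Kb$-split, and it contains $s$. If $a$ is a root of $S'$ in $G_s^*$, then $a(s)=1$, so $a$ or $2a$ is a root of $\sG_s$. The Frobenius-stable positive system of $\sG_s$ thus gives one for $G^*_s$, and hence a Borel subgroup defined over $K$.
\end{proof}

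Haar measures on two inner forms are \emph{compatible} if they come from invariant top-degree forms that correspond under the inner twist, scaled by the same constant. We use a rescaling of the measure in \cite[\S4]{Gross}; see also \cite[\S1]{KoTam}.

\begin{lem}\label{lem:measure}
For each connected reductive group $I$ over $K$, there is a Haar measure $\nu_I$ on $I(K)$ which gives every parahoric subgroup $Q$ the volume $|\sQ(k)|_{p'}$. These measures are compatible between inner forms.
\end{lem}

\begin{proof}
The Iwahori subgroups are conjugate. One contained in $Q$, with reductive quotient $\sT$, has index $|\sQ(k)|_{p'}/|\sT(k)|$ in $Q$. So $\nu_I$ exists.

A generator of the top-degree invariant forms on the Iwahori group scheme gives the Iwahori subgroup the volume $|\sT(k)|q^{-\dim\sT}$. Here $\dim\sT$ is the $\Kb$-rank of $I$, which is the same for all inner forms. An inner twist may be chosen to be defined over an unramified extension and to identify the Iwahori group schemes there. It then matches their generators up to a unit.
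\end{proof}

We abbreviate $\nu_{G_\delta}(Z_J(\delta))$ to $\nu(Z_J(\delta))$. For $t\in P$ $p$-regular, Lemma~\ref{lem:cent} gives
\begin{equation}\label{eq:vol}
\nu(Z_{P_+}(t))=|\sP_t^\circ(k)|_p^{-1},\qquad
\nu(Z_P(t))=|\sP_t(k)|\cdot|\sP_t^\circ(k)|_p^{-1}.
\end{equation}

\begin{defn}\label{def:JL}
For $\sigmabar\in R(J)$, let $\JL(\sigmabar)\in R(\sG(k))\otimes\Qpbar$ be the element whose Brauer character at a $p$-regular $s\in P_0$ is
\[
\chi_{\JL(\sigmabar)}(s)=e(G)\,|\sG_s(k)|_{p'}\sum_{t\in J/\sim,\ t\approx s}\frac{e(G_t)\,\chi_{\sigmabar}(t)}{\nu(Z_J(t))}.
\]
\end{defn}

To describe $\JL$ in terms of finite groups, let $P$ be a parahoric subgroup. A maximal $k$-torus $\sT$ of $\sP$ lifts to a maximal $\Kb$-split $K$-torus of $G$, whose image under $\psi$ is conjugate to $S$. This identifies $X^*(\sT)$ with $X^*(S)$, canonically up to $W_0$. The Weyl group of $\sP$ becomes a subgroup of $W_0$, and the two Frobenius actions differ by some $w\in W_0$.

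We use this in two ways. We identify $\sT$ with a maximal torus of $\sG$ of type $w$. Also, a virtual algebraic representation $V$ of $\sG_{\bar k}$ determines a virtual algebraic representation $V_\sP$ of $\sP_{\bar k}$ with the same formal character. Their Brauer characters satisfy $\chi_{V_\sP}(t)=\chi_V(s)$ for $t\approx s$. We write $\langle\,,\rangle$ for the pairing $\dim\Hom$ between projective modules and arbitrary modules.

\begin{thm}\label{thm:JL}
\leavevmode
\begin{enumerate}
\item We have $\JL(\Ind_J^{J'}\sigmabar)=\JL(\sigmabar)$ for $J\subset J'$, and $\JL(\sigmabar\otimes\overline W)=\JL(\sigmabar)\otimes\overline W$.
\item For $\sigmabar\in R(\sP(k))$ and $V$ as above,
\[
\langle\St_\sG\otimes V,\JL(\sigmabar)\rangle=\langle\St_\sP\otimes V_\sP,\sigmabar\rangle.
\]
\item The map $\JL$ takes $R(J)$ into $R(\sG(k))$.
\item For every character $\theta$ of $\sT(k)$, we have $\JL\bigl(\epsilon_\sP\overline{R_\sT^\sP(\theta)}\bigr)=\epsilon_\sG\overline{R_\sT^\sG(\theta)}$.
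\end{enumerate}
\end{thm}

\begin{proof}
(1) The Brauer character of $\Ind_J^{J'}\sigmabar$ at $t'$ is $\sum_t[Z_{J'}(t):Z_J(t)]\chi_{\sigmabar}(t)$, summed over the $J$-classes in the $J'$-class of $t'$. This gives the first identity. The second holds because $\chi_W(t)=\chi_W(s)$.

(2) By Lemmas~\ref{lem:cent} and~\ref{lem:classes}, $e(G)=\epsilon_\sG\epsilon_\sP$ and $e(G_t)=\epsilon_{\sG_s}\epsilon_{\sP_t^\circ}$. The Steinberg character of $\sP(k)$ at $t$ is $\epsilon_\sP\epsilon_{\sP_t^\circ}|\sP^\circ_t(k)|_p$, and similarly for $\sG$. Using (\ref{eq:vol}), Definition~\ref{def:JL} becomes
\[
\frac{\chi_{\St_\sG}(s)\,\chi_{\JL(\sigmabar)}(s)}{|\sG_s(k)|}
=\sum_{t\approx s}\frac{\chi_{\St_\sP}(t)\,\chi_{\sigmabar}(t)}{|\sP_t(k)|}.
\]
Multiply by $\chi_V(s^{-1})$ and sum over the classes $s$. By Lemma~\ref{lem:classes}, each semisimple class of $\sP(k)$ appears exactly once on the right.

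(3) By (1) we may take $J=P$. Lusztig \cite{Lusztig} proved that tensoring with $\St_\sG$ maps $R(\sG(k))$ onto the Grothendieck group of projective $\Fpbar[\sG(k)]$-modules. Since $\sG_{\mathrm{der}}$ is simply connected, every simple module is the restriction of an algebraic one. So by (2), $\JL(\sigmabar)$ pairs integrally with all projective modules. Its coefficients are its pairings with the indecomposable ones.

(4) We have $\St_\sG\otimes\epsilon_\sG R_\sT^\sG(\theta)=\epsilon_\sT\Ind_{\sT(k)}^{\sG(k)}\theta$, and likewise for $\sP$ \cite[Proposition 7.3]{DL}. By (2), both sides of (4) therefore pair with $\St_\sG\otimes V$ to give $\epsilon_\sT\langle V|_{\sT(k)},\theta\rangle$.
\end{proof}

\begin{rem}
Let $G=\GL_m(D)$ with $D$ of degree $d$, and let $P=\GL_m(\cO_D)$. Then $\sP(k)=\GL_m(\mathbb F_{q^d})$ is a twisted Levi subgroup of $\GL_{md}(k)$. Deligne--Lusztig characters span $R(P)\otimes\Q$, so by (4) the map $\JL$ is $(-1)^{md-m}$ times Lusztig induction. For $m=1$ it is the map of \cite{Dotto}. For $m=1$ and $d=2$, Definition~\ref{def:JL} gives the values $(q-1)\chi(x)$, $-\chi(z)-\chi(z^q)$ and $0$ of \cite[\S2]{GG}.
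\end{rem}

Now let $G$ be arbitrary. Choose a central extension $\wt G^*$ of $G^*$ by an induced torus $Z$, with simply connected derived group. Let $\wt G$ be the corresponding extension of $G$. The inertial coinvariants of $X_*(Z)$ are torsion free, so they inject into those of $\pi_1(\wt G)$. As $\wt G(K)\to G(K)$ and the Kottwitz homomorphism of $Z$ are surjective, we obtain an exact sequence
\[
1\to Z(K)_0\to\wt G(K)_0\to G(K)_0\to1.
\]
Let $\wt J\subset\wt G(K)_0$ be the preimage of $J$, and let $P_0$ be the image of $\wt P_0$. An element of $R(\wt J)$ comes from $R(J)$ exactly when its Brauer character is invariant under translation by the $p$-regular elements of $Z(K)_0$. Definition~\ref{def:JL} preserves this invariance, so it induces a map $\JL\colon R(J)\to R(P_0)=R(\sG(k))$. Theorem~\ref{thm:main} will show that this map does not depend on the extension.

\section{Transfer of types and supercuspidal representations}

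\subsection{Types}
Let $\gamma\in G^*(K)$ be semisimple with connected centraliser. Let $f$ be a locally constant compactly supported measure on $G(K)$. Its stable orbital integral is $\SO_\gamma(f)=\sum e(G_\delta)O_\delta(f)$, where the sum is over the $G(K)$-classes $\delta\approx\gamma$, and $O_\delta$ is formed using $\nu_{G_\delta}$.

We regard a virtual type $\sigma$ on $J$ as the measure $\chi_\sigma\,dg$, where $J$ has volume one. The classes $\delta\approx\gamma$ are closed and finite in number, so they meet $J$ in finitely many $J$-orbits. Integrating over these orbits gives
\begin{equation}\label{eq:SO}
\SO_\gamma(\sigma)=\sum_{\delta\in J/\sim,\ \delta\approx\gamma}\frac{e(G_\delta)\,\chi_\sigma(\delta)}{\nu(Z_J(\delta))}.
\end{equation}

We need the following known results.

\begin{thm}\label{thm:known}
\leavevmode
\begin{enumerate}
\item \textup{(Waldspurger \cite{Wa}.)} For every $f$ on $G(K)$ there is an $f^*$ on $G^*(K)$ with $\SO_\gamma(f^*)=\SO_\gamma(f)$ for all strongly regular $\gamma\in G^*(K)$.
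\item \textup{(Kottwitz \cite[Proposition 2]{KoTam}.)} If $G_{\mathrm{der}}$ is simply connected, then any such $f^*$ satisfies the same equality for all semisimple $\gamma\in G^*(K)$.
\end{enumerate}
\end{thm}

Part (2) requires compatible measures on the centralisers, which we have by Lemma~\ref{lem:measure}.

\begin{defn}\label{def:transfer}
A virtual type $\sigma^*$ on $P_0$ is a \emph{transfer} of a virtual type $\sigma$ on $J$ if $\SO_\gamma(\sigma^*)=e(G)\SO_\gamma(\sigma)$ for all strongly regular $\gamma\in G^*(K)$.
\end{defn}

To interpret this, let $\Theta$ be a stable virtual character of $G^*(K)$. Its Jacquet--Langlands transfer is the locally integrable function $\Theta_G$ on $G(K)$ with $\Theta_G(\delta)=e(G)\Theta(\gamma)$ for strongly regular $\delta\approx\gamma$. Define the multiplicity
\[
m(\sigma,\Theta)=\int_J\chi_\sigma(g^{-1})\,\Theta_G(g)\,dg.
\]
If $\Theta_G$ is the character of $\pi$, this is $\dim\Hom_J(\sigma,\pi)$. For any transfer $\sigma^*$ of $\sigma$, the Weyl integration formula gives
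\begin{equation}\label{eq:mult}
m(\sigma^*,\Theta)=m(\sigma,\Theta).
\end{equation}
Conversely, (\ref{eq:mult}) for all tempered $\Theta$ implies that $\sigma^*$ is a transfer, by the density of stable tempered characters \cite{Arthur}. So Definition~\ref{def:transfer} includes the inertial Jacquet--Langlands correspondences of \cite{GG,Dotto}.

We record the effect of the extension $\wt G\to G$. Let $\wt\sigma$ be the inflation of $\sigma$ to $\wt J$. Let $\wt\gamma\in\wt G^*(K)_0$ be semisimple, and suppose that its image $\gamma$ has connected centraliser. The centraliser of $\wt\gamma$ is then the full preimage of that of $\gamma$. Hence each $\delta\approx\gamma$ has a unique lift $\wt\delta\approx\wt\gamma$. This lift lies in $\wt G(K)_0$, because it has the same image as $\wt\gamma$ in $\wt G/\wt G_{\mathrm{der}}$. By (\ref{eq:SO}),
\begin{equation}\label{eq:z}
\SO_{\wt\gamma}(\wt\sigma)=\nu_Z(Z(K)_0)^{-1}\SO_\gamma(\sigma).
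\end{equation}
The elements with strongly regular image are dense. So $\sigma^*$ is a transfer of $\sigma$ if and only if the same is true of their inflations.

\begin{prop}\label{prop:exist}
Every virtual type $\sigma$ on $J$ has a transfer to $P_0$.
\end{prop}

\begin{proof}
A transfer of $\wt\sigma$ remains one after averaging its translates by $Z(K)_0$, and it then descends to $P_0$. So we may assume that $G_{\mathrm{der}}$ is simply connected.

Choose representatives $s$ for the $p$-regular classes of $P_0$. Fix one, and put $I=G_s^*$ and $Q_s=Z_{P_0}(s)$. Let $\mathcal V$ be the set of topologically unipotent elements of $I(K)_0$. Each of them lies in a parahoric subgroup, and so, by Sylow's theorem, in the pro-$p$ radical of an Iwahori subgroup. Thus $\mathcal V$ is open. Since $Q_s$ is parahoric (Lemma~\ref{lem:classes}), $\mathcal V$ is covered by conjugates of $Q_s$.

Topological unipotence is a congruence condition on the characteristic polynomial in a faithful representation. The Kottwitz invariant of a strongly regular element can be computed in its centraliser. So $\mathcal V$ is closed, and both conditions defining it are preserved by stable conjugacy of strongly regular elements, also across inner forms.

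For each $t\in J/{\sim}$ with $t\approx s$, the group $G_t$ is an inner form of the quasi-split group $I$. Let $f_t$ be the measure $\chi_\sigma(tu)\,du$ on the topologically unipotent elements $u$ of $Z_J(t)$, where $Z_J(t)$ has volume one. It is supported in $G_t(K)_0$, by Lemma~\ref{lem:cent}(2). By Theorem~\ref{thm:known}(1) it has a transfer $f_t^*$ to $I(K)$, and by the last paragraph we may take $f_t^*$ to be supported on $\mathcal V$.

Cut the support of $\sum_tf^*_t$ into finitely many compact open pieces, conjugate each piece into $Q_s$, and average under conjugation by $Q_s$. These steps do not change orbital integrals. We obtain a locally constant class function $\xi_s$ on $Q_s$, supported on topologically unipotent elements, with
\begin{equation}\label{eq:xi}
\SO^I_u(\xi_s)=e(G)\sum_{t\approx s}\SO_u^{G_t}(f_t)
\end{equation}
for all strongly regular $u\in I(K)$.

Define a class function $\chi_{\sigma^*}$ on $P_0$ by $\chi_{\sigma^*}(su)=\xi_s(u)$, for $u\in Q_s$ topologically unipotent. To see that it is locally constant, choose an open normal pro-$p$ subgroup $U$ of $P_0$ such that each $\xi_s$ is invariant under translation by $U\cap Q_s$. Any element of $suU$ is $U$-conjugate to $su'$ with $u'\in u(U\cap Q_s)$, so $\chi_{\sigma^*}$ factors through $P_0/U$.

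Let $\gamma$ be strongly regular. Both $\SO_\gamma(\sigma)$ and $\SO_\gamma(\sigma^*)$ vanish unless $\gamma$ is stably conjugate to some $su$, with $u\in G_s^*(K)$ topologically unipotent. So take $\gamma=su$. By uniqueness of the topological Jordan decomposition, a $J$-class $\delta\approx\gamma$ amounts to a $J$-class $t\approx s$ together with a $Z_J(t)$-class $u'$ which is stably conjugate to $u$ under the inner twist $G_t\to I$. Moreover $Z_J(\delta)$ is the centraliser of $u'$ in $Z_J(t)$. So (\ref{eq:SO}) gives
\[
\SO_\gamma(\sigma)=\sum_{t\approx s}\SO_u^{G_t}(f_t).
\]
The same argument for $P_0$ has only the term $t=s$, by Lemma~\ref{lem:classes}, and gives $\SO_\gamma(\sigma^*)=\SO^I_u(\xi_s)$. The result follows from (\ref{eq:xi}).
\end{proof}

\subsection{Supercuspidal representations}
In this subsection only, assume that $G$ is tamely ramified, that $G_{\mathrm{der}}$ is simply connected, and that $p$ does not divide the order of the absolute Weyl group. Every supercuspidal representation then arises from Yu's construction \cite{Yu,Fintzen}.

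Yu's data include twisted Levi subgroups $G^0\subsetneq\dots\subsetneq G^d=G$, a point $x$ of the building of $G^0$, and characters $\phi_i$ of $G^i(K)$. For $i<d$ the character $\phi_i$ is generic of depth $r_i$, where $0<r_0<\dots<r_{d-1}$. Let $P$ be the parahoric subgroup of $G(K)$ at $x$, and put
\[
J_+=G^0(K)_{x,0+}\prod_{i<d}G^{i+1}(K)_{x,r_i/2},\qquad J=(P\cap G^0(K))J_+,\qquad \sJ=J/J_+.
\]
Yu attaches to the $\phi_i$ a representation $\kappa$ of a group containing $J$. The types we consider are $\sigma=\rho\otimes\kappa|_J$, with $\rho$ a representation of the finite group $\sJ$.

Let $\fg^i$ be the Lie algebra of $G^i$, and let $\fm_i$ be the complement of $\fg^i$ in $\fg^{i+1}$ given by the root spaces. Lift each $p$-regular element of $\sJ$ to a $p$-regular $t\in P\cap G^0(K)$. Put
\[
d_0(t)=\dim_k(\fg^0_{x,0}/\fg^0_{x,0+})^t,\qquad n_i(u)=\dim_k(\fm_{i,x,u}/\fm_{i,x,u+})^t.
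\]
On $P\cap G^0(K)$, the representation $\kappa$ is $\phi=\prod\phi_i$ times the Weil representations of the symplectic spaces $\fm_{i,x,r_i/2}/\fm_{i,x,(r_i/2)+}$. By \cite[Corollary 4.8.1]{Gerardin}, there is an explicit sign $\varepsilon(t)$ with
\begin{equation}\label{eq:Weil}
\chi_\kappa(t)=\varepsilon(t)\,\phi(t)\prod_{i<d}q^{n_i(r_i/2)/2}.
\end{equation}

\begin{thm}\label{thm:Yu}
For $\sigma=\rho\otimes\kappa|_J$ we have
\[
\chi_{\JL(\sigmabar)}(s)=e(G)\frac{|\sG_s(k)|_{p'}}{|\sJ|}\sum_{t\in\sJ,\ t\approx s}e(G_t)\,\varepsilon(t)\,\phi(t)\,\chi_\rho(t)\,q^{a(t)/2},
\]
where the sum is over $p$-regular elements, and
\[
a(t)=d_0(t)-\dim S+\sum_{i<d}r_i\dim_K\fm_i^t.
\]
\end{thm}

\begin{proof}
We have $\nu(Z_J(t))=|Z_\sJ(t)|\,\nu(Z_{J_+}(t))$. By Definition~\ref{def:JL}, it suffices to show that $|\chi_\kappa(t)/\phi(t)|=q^{a(t)/2}\nu(Z_{J_+}(t))$.

By (\ref{eq:vol}), $\nu(Z_{P_+}(t))=q^{-(\dim\sP_t-\dim S)/2}$, and $\dim\sP_t=d_0(t)+\sum_in_i(0)$. Filter $P_+$ and $J_+$ by the Moy--Prasad filtration. Taking $t$-invariants is exact, so
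\[
\log_q[Z_{P_+}(t):Z_{J_+}(t)]=\sum_{i<d}\ \sum_{0<u<r_i/2}n_i(u).
\]
In view of (\ref{eq:Weil}), it remains to prove that
\begin{equation}\label{eq:count}
n_i(0)+2\sum_{0<u<r_i/2}n_i(u)+n_i(r_i/2)=r_i\dim_K\fm_i^t.
\end{equation}

The function $n_i$ has period $1$, and its sum over $[0,1)$ is $\dim_K\fm_i^t$. An invariant bilinear form \cite[Proposition 4.1]{AR} pairs the graded pieces of $\fm_i$ in degrees $u$ and $-u$ perfectly. If $X_i$ is the generic element representing $\phi_i$, then $X_i([\,\cdot\,,\cdot\,])$ pairs the pieces in degrees $u$ and $r_i-u$ perfectly, by Yu's condition GE1. Both pairings are $t$-invariant, so $n_i(u)=n_i(-u)=n_i(r_i-u)$. Thus $n_i$ also has period $r_i$, and the left side of (\ref{eq:count}) is its sum over $[0,r_i)$. Computing the mean of $n_i$ with each of its two periods gives (\ref{eq:count}).
\end{proof}

\begin{cor}\label{cor:toral}
Suppose that $d=1$, that $G^0$ is an unramified torus with reduction $\sT$, and that $\rho$ is trivial. Let $r=r_0$, and let $\theta$ be the restriction of $\phi$ to the Teichm\"uller lift of $\sT(k)$. There is a character $\eta\colon\sT(k)\to\{\pm1\}$ such that
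\[
\JL(\sigmabar)=\epsilon_\sG\epsilon_\sT\,\overline{R_\sT^\sG(\theta\eta)}\otimes\overline{\St}_\sG^{\otimes r}.
\]
\end{cor}

\begin{proof}
Here $r\in\Z$, $\sJ=\sT(k)$ and $q^{a(t)/2}=|\sG_s(k)|_p^r$. By \cite[Proposition 7.3]{DL}, the character of $\epsilon_\sG\epsilon_\sT R_\sT^\sG(\theta\eta)$ at $s$ is
\[
\epsilon_\sG\epsilon_{\sG_s}\frac{|\sG_s(k)|_{p'}}{|\sT(k)|}\sum_{t\approx s}\theta\eta(t).
\]
So we must show that $e(G)e(G_t)\varepsilon(t)=\eta(t)(\epsilon_\sG\epsilon_{\sG_s})^{r+1}$.

Call a Frobenius orbit of roots \emph{symmetric} if it is stable under negation. If $\sH$ has maximal torus $\sT$, then $\epsilon_\sH\epsilon_\sT$ is $-1$ to the number of positive roots made negative by Frobenius. This number has the parity of the number of symmetric orbits.

Consider the symmetric orbits of roots $\alpha$ of $G$ with $\alpha(t)\ne1$. For each, the jumps of the filtration at $x$ form a coset of $\Z$ stable under negation. Let $b_0$ and $b_1$ be the numbers of orbits with jumps $\Z$ and $\frac12+\Z$ respectively. Then $\epsilon_\sG\epsilon_{\sG_s}=(-1)^{b_0+b_1}$ and $\epsilon_\sP\epsilon_{\sP_t^\circ}=(-1)^{b_0}$, so $e(G)e(G_t)=(-1)^{b_1}$.

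By \cite[Corollary 4.8.1]{Gerardin}, $\varepsilon(t)$ is a quadratic character $\eta(t)$ times $-1$ to the number of these orbits with a jump at $r/2$. That number is $b_0$ for $r$ even and $b_1$ for $r$ odd. The required identity follows in both cases.
\end{proof}

\section{Compatibility with reduction modulo $p$}

We return to an arbitrary connected reductive group $G$ and an arbitrary prime $p$.

\begin{thm}\label{thm:main}
Let $\sigma$ be a virtual type on $J$. Then $\sigma$ has a transfer $\sigma^*$ to $P_0$. For every such transfer and every algebraic representation $W$,
\[
\JL(\overline{\sigma\otimes W})=\overline{\sigma^*\otimes W}.
\]
If $\sigma$ is a representation, then both sides lie in $R(\sG(k))$.
\end{thm}

\begin{proof}
Existence is Proposition~\ref{prop:exist}. For the rest we may inflate to $\wt G$, and so assume that $G_{\mathrm{der}}$ is simply connected. Integrality is Theorem~\ref{thm:JL}(3), and by Theorem~\ref{thm:JL}(1) we may take $W$ to be trivial.

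Let $s\in P_0$ be $p$-regular. By Lemma~\ref{lem:classes}, the sum (\ref{eq:SO}) for $\SO_s(\sigma^*)$ has a single term, and $e(G_s^*)=1$. Thus
\begin{equation}\label{eq:Brauer}
\chi_{\sigma^*}(s)=|\sG_s(k)|_{p'}\SO_s(\sigma^*).
\end{equation}
By Theorem~\ref{thm:known}(2), $\SO_s(\sigma^*)=e(G)\SO_s(\sigma)$. Substituting (\ref{eq:SO}) for $\SO_s(\sigma)$ gives exactly the formula of Definition~\ref{def:JL}.
\end{proof}

The same method applies to endoscopy. Assume that $G_{\mathrm{der}}$ is simply connected. Let $H$ be an endoscopic group of $G$, with a choice of $L$-embedding and of transfer factor $\Delta$. Let $P_H$ be the analogue of $P_0$ for the quasi-split group $H$, with reductive quotient $\sH$. We call a virtual type $\sigma^H$ on $P_H$ an \emph{endoscopic transfer} of $\sigma$ if
\[
\SO_\gamma(\sigma^H)=\sum_\delta\Delta(\gamma,\delta)\,O_\delta(\sigma)
\]
for all strongly $G$-regular compact elements $\gamma\in H(K)_0$.

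The roots of $H$ form a subset of the roots of $G$. A semisimple element of $H(K)$ is \emph{$(G,H)$-regular} if none of the remaining roots is trivial on it. For an algebraic representation $W$, let $W_H$ be the virtual algebraic representation of $\Res_{K/\Q_p}H$ with the same formal character.

\begin{thm}\label{thm:endo}
Let $U$ be a virtual algebraic representation of $\Res_{K/\Q_p}H$ whose character vanishes on the semisimple elements of $H(K)$ which are not $(G,H)$-regular. There is a homomorphism $\mathcal E_U\colon R(J)\to R(\sH(k))\otimes\Qpbar$ with the following property. Every virtual type $\sigma$ on $J$ has an endoscopic transfer $\sigma^H$, and for all such $\sigma^H$ and all $W$,
\[
\mathcal E_U(\overline{\sigma\otimes W})=\overline{\sigma^H\otimes U\otimes W_H}.
\]
\end{thm}

\begin{proof}
By \cite{Wa,Ngo}, $\sigma$ has a Langlands--Shelstad transfer $f^H$. The compact elements of $H(K)_0$ form an open and closed stable set, which is the union of the parahoric subgroups. The restriction of $f^H$ to this set has the same orbital integrals as a finite sum of virtual types on parahoric subgroups. Proposition~\ref{prop:exist}, applied to $H$, now provides $\sigma^H$.

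Let $s\in P_H$ be $p$-regular and $(G,H)$-regular. Then $H_s$ is connected \cite[Lemma 3.2]{KoEST}. By (\ref{eq:z}) and (\ref{eq:Brauer}), $\chi_{\sigma^H}(s)=c_s\SO_s(\sigma^H)$ for a constant $c_s$ depending only on $s$. By (\ref{eq:z}) and Theorem~\ref{thm:known}(2), $\SO_s(\sigma^H)=\SO_s(f^H)$.

Langlands and Shelstad \cite[Lemma 2.4.A]{LS} show that $\Delta$ extends to $(G,H)$-regular elements, and that $\SO_s(f^H)=\sum_t\Delta(s,t)e(G_t)O_t(\sigma)$. The $t$ which contribute are $p$-regular, and satisfy $\chi_W(t)=\chi_{W_H}(s)$. So the Brauer character of $\overline{\sigma^H\otimes U\otimes W_H}$ at $s$ is
\[
c_s\,\chi_U(s)\sum_{t\in J/\sim}\Delta(s,t)\frac{e(G_t)\,\chi_{\overline{\sigma\otimes W}}(t)}{\nu(Z_J(t))}.
\]
At the other $p$-regular elements it is zero, because $\chi_U$ is. These values depend only on $\overline{\sigma\otimes W}$, and they define $\mathcal E_U$.
\end{proof}

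\begin{rem}
Suppose there are weights $\eta_G$ and $\eta_H$ of the Weil restrictions of $G$ and $H$ which pair to $1$ with the respective simple coroots. The natural choice of $U$ then has character $e^{\eta_G-\eta_H}\prod(1-e^{-\alpha})$, with $\alpha$ running over the positive roots not belonging to $H$. If $W$ has highest weight $\lambda$, Weyl's formula shows that $U\otimes W_H$ is the alternating sum of the irreducible representations with $H$-dominant highest weights $w(\lambda+\eta_G)-\eta_H$. These correspond to the Hodge types for $H$ which induce the given Hodge type for $G$.

The factor $U$ cannot be omitted. Take $G=\SL_2$ with $p$ odd, and let $H$ be a ramified torus. Let $\sigma$ be the difference of the two representations of $\SL_2(k)$ of dimension $(q+1)/2$ in the reducible quadratic principal series. Then $\sigmabar=0$. But $\chi_{\sigma^H}(1)$ is a non-zero multiple of an unstable regular unipotent orbital integral of $\sigma$ \cite{LL}, and this integral does not vanish.
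\end{rem}

\section{The Breuil--M\'ezard conjecture for inner forms}

Let ${}^CG$ be the $C$-group of $G$ \cite{BuG}, which is the same for all inner forms. Fix a continuous mod $p$ parameter $\rhobar$ of the absolute Galois group of $K$, valued in ${}^CG$. For a dominant weight $\lambda$, let $W_\lambda$ be the algebraic representation of highest weight $\lambda$.

Consider the potentially semistable lifting rings of $\rhobar$ \cite{BeG} of the regular Hodge type attached to $\lambda$, for all inertial types. Let $\mathcal C(\lambda)$ be the set of geometric irreducible components of their generic fibres. For $C\in\mathcal C(\lambda)$, let $Z(C)$ be the cycle of the special fibre of the closure of $C$. It lies in the group $\mathcal Z$ of cycles on the special fibre of the universal lifting ring, where we allow finite extensions of the coefficients.

The local Langlands conjecture attaches to $C$ a stable character $\Theta_C$ of $G^*(K)$, namely the stable standard character of the Weil--Deligne parameter at a general point of $C$. Our result does not depend on that conjecture. We fix \emph{any} assignment $C\mapsto\Theta_C$ of stable virtual characters such that, for each $\lambda$, each representation of $P_0$ has non-zero multiplicity in $\Theta_C$ for only finitely many $C\in\mathcal C(\lambda)$. Following Shotton's formulation for $\GL_n$ \cite{Shotton}, we allow all representations of $J$.

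\begin{conj}[The Breuil--M\'ezard conjecture for $(G,J)$]\label{conj:BM}
There is a homomorphism $\iota_J\colon R(J)\to\mathcal Z$ such that
\[
\iota_J(\overline{\sigma\otimes W_\lambda})=\sum_{C\in\mathcal C(\lambda)}m(\sigma,\Theta_C)\,Z(C)
\]
for every finite-dimensional smooth representation $\sigma$ of $J$ and every $\lambda$.
\end{conj}

Of course this is expected only for the assignment given by local Langlands. Taking Hilbert--Samuel multiplicities for $\GL_2(\cO_K)$ and $\cO_D^\times$ recovers the two conjectures of \cite[\S5]{GG}.

\begin{thm}\label{thm:BM}
Suppose that Conjecture~\ref{conj:BM} holds for $(G^*,P_0)$. Then it holds for every inner form $G$ of $G^*$ and every $J$, and necessarily $\iota_J=\iota_{P_0}\circ\JL$.
\end{thm}

\begin{proof}
Extend $\iota_{P_0}$ linearly over $\Qpbar$, so that the conjecture holds for virtual types on $P_0$. Let $\sigma^*$ be a transfer of $\sigma$. By Theorem~\ref{thm:main} and (\ref{eq:mult}),
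\begin{align*}
\iota_{P_0}\bigl(\JL(\overline{\sigma\otimes W_\lambda})\bigr)
&=\iota_{P_0}(\overline{\sigma^*\otimes W_\lambda})\\
&=\sum_Cm(\sigma^*,\Theta_C)Z(C)=\sum_Cm(\sigma,\Theta_C)Z(C).
\end{align*}
Since $\JL$ is integral, $\iota_{P_0}\circ\JL$ takes values in $\mathcal Z$. Uniqueness holds because the classes $\sigmabar$ span $R(J)$.
\end{proof}

The theorem concerns the cycle identities only. We make no claim that $\iota_J$ takes Serre weights to effective cycles.

Now let $K=\Q_p$, and let $G^*$ be unramified, with simply connected derived group, connected centre and a twisting element. Write $\varrho$ for the twisting element, and $h_\mu$ for the maximum of $\langle\mu,\alpha^\vee\rangle$ over the roots $\alpha$. A tame inertial type $\tau$ corresponds to a pair $(\sT,\theta)$, and one sets $\sigma(\tau)=\epsilon_\sG\epsilon_\sT R_\sT^\sG(\theta)$. The main theorem of \cite{FLH} gives a homomorphism $\iota$ from $R(\sG(k))$ to cycles with rational coefficients on the Emerton--Gee stack, such that
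\[
\iota(\overline{\sigma(\tau)\otimes W_\lambda})=[\mathcal X^{\lambda+\varrho,\tau}_{\mathbb F}]
\]
whenever $\tau$ is $2h_{\lambda+\varrho}$-generic. The right side is the special fibre of the potentially crystalline stack.

\begin{cor}\label{cor:FLH}
Let $P$ be a parahoric subgroup of any inner form of $G^*$. Let $\tau$ be a $2h_{\lambda+\varrho}$-generic tame type whose torus $\sT$ comes from $\sP$, and put $\sigma_P(\tau)=\epsilon_\sP\epsilon_\sT R^\sP_\sT(\theta)$. Then
\[
(\iota\circ\JL)(\overline{\sigma_P(\tau)\otimes W_\lambda})=[\mathcal X^{\lambda+\varrho,\tau}_{\mathbb F}].
\]
\end{cor}

\begin{proof}
Apply parts (1) and (4) of Theorem~\ref{thm:JL}.
\end{proof}

The weight part of Serre's conjecture identifies the weights of a Hecke eigensystem with the weights whose Breuil--M\'ezard cycles are non-zero \cite{GHS}. So the formula $\iota_J=\iota_{P_0}\circ\JL$ predicts a relation between weights on different inner forms. We end by proving such a relation directly.

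Let $F$ be a totally real field, with a place $v\mid p$ such that $F_v=K$, and fix a finite place $w\nmid p$. Let $\bG$ be an absolutely almost simple, simply connected group over $F$, compact at all infinite places, with $\bG_v=G^*$. Let $\bG'$ be an inner form of $\bG$ whose class is locally trivial outside $\{v,w\}$, and put $G=\bG'_v$. Every inner form $G$ of $G^*$ arises in this way, by \cite[Proposition 2.6]{KoEST}.

Identify the two groups at the places outside $\{v,w\}$. Fix a compact open subgroup $U=\prod U_u$ of $\bG(\A_F^{\infty,v,w})$ with some $U_u$ torsion free. Let $\TT$ be the ring generated by the spherical Hecke operators at the places $u\nmid pw$ where $U_u$ is hyperspecial. Let $\mathfrak n$ be a maximal ideal of $\TT\otimes\Fpbar$. For a parahoric subgroup $Q$ of $\bG'(F_w)$ and a smooth $J$-module $\sigma$, put
\[
M(Q,\sigma)=\bigl(C^\infty(\bG'(F)\backslash\bG'(\A_F^\infty)/UQ,\Z)\otimes\sigma\bigr)^J.
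\]
This is exact in $\sigma$, because our assumption on $U$ makes $J$ act freely on the double quotient. So we may define a homomorphism $\mu_{\bG'}\colon R(J)\to\Z$ by
\[
\mu_{\bG'}(\sigmabar)=\sum_Q(-1)^{r(Q)}\dim M(Q,\sigmabar)_{\mathfrak n}.
\]
Here $Q$ runs over the parahoric subgroups containing a fixed Iwahori subgroup, and $r(Q)$ is the relative semisimple rank of the reductive quotient. Define $\mu_\bG\colon R(P_0)\to\Z$ in the same way.

The number $\mu_{\bG'}(\sigmabar)$ is the multiplicity of $\mathfrak n$ among the forms of weight $\sigmabar$ which are new at $w$. More precisely, suppose that $\mathfrak n$ is not the eigensystem of the constant function, and that $\sigmabar$ is the reduction of $\sigma$. Then $\mu_{\bG'}(\sigmabar)$ counts the eigenforms with coefficients in $\sigma$ which lift $\mathfrak n$ and are Steinberg at $w$ \cite[Theorem $2'$]{KoTam}.

\begin{thm}\label{thm:global}
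For every $\mathfrak n$ and every $J$, we have $\mu_{\bG'}=\mu_\bG\circ\JL$.
\end{thm}

\begin{proof}
Let $\sigma$ be a smooth $\Qpbar$-representation of $J$, and let $\sigma^*$ be a transfer. We claim that
\begin{equation}\label{eq:Hecke}
\sum_Q(-1)^{r(Q)}M(Q,\sigma)\ \text{ for }\bG'\qquad\text{and}\qquad\sum_Q(-1)^{r(Q)}M(Q,\sigma^*)\ \text{ for }\bG
\end{equation}
are equal as virtual $\TT$-modules. Granting this, reduce stable lattices modulo $p$. By exactness and Theorem~\ref{thm:main}, we get $\mu_{\bG'}(\sigmabar)=\mu_\bG(\overline{\sigma^*})=\mu_\bG(\JL(\sigmabar))$. This suffices, as the $\sigmabar$ span $R(J)$.

To prove the claim we compare traces of $h\in\TT$. The trace on the first module is $(-1)^{\operatorname{rk}\bG'_w}$ times the trace of $f'=f_\infty\otimes\sigma\otimes f_{\mathrm{EP}}\otimes h$ on $L^2(\bG'(F)\backslash\bG'(\A_F))$. Here $f_\infty$ is the Haar probability measure, $f_{\mathrm{EP}}$ is the Euler--Poincar\'e function at $w$, and $h$ is taken at level $U$.

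Kottwitz shows in \cite{KoTam}, using \cite[\S9]{KoEST}, that the presence of $f_{\mathrm{EP}}$ kills all the endoscopic terms in the trace formula. (The Hasse principle needed for $E_8$ was later proved by Chernousov.) As the Tamagawa number is one, the trace of $f'$ is $\sum_\gamma\SO_\gamma(f')$. The sum is over the elliptic semisimple stable classes of the quasi-split inner form over $F$, and the centralisers carry Tamagawa measures. The same formula holds for $\bG$, with $\sigma^*$ in place of $\sigma$.

We compare the local factors of $\SO_\gamma$ for the two groups. Outside $\{v,w\}$ they are identical. At $w$ they agree by \cite[Theorems 1 and 2]{KoTam}. At $v$ they differ by $e(G)$, by Theorem~\ref{thm:known}(2). Finally, the product formula for Kottwitz signs \cite{KoSign} gives $e(G)=(-1)^{\operatorname{rk}\bG_w-\operatorname{rk}\bG_w'}$. So the two modules in (\ref{eq:Hecke}) have the same traces, and the claim follows.
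\end{proof}

\end{document}
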